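\documentclass{article}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cat}{{}^\frown}
\newcommand{\Pow}{\mathcal P}
\newcommand{\tp}{{\tt tp}}
\newcommand{\cl}{{\tt cl}}
\newcommand{\dom}{{\tt dom}}
\newcommand{\pos}{{\tt pos}}
\newcommand{\ext}{{\tt ext}}

\title{New Foundations has the strength of\\ simple type theory with infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Quine's set theory NF is equiconsistent with the simple theory of types with the axiom of infinity. This was conjectured by Holmes and Wilshaw, whose consistency proof uses a cardinal of size at least $\beth_{\omega_1}$. In fact, what NF proves about the iterated power sets of an arbitrary infinite set is exactly what type theory proves. In particular, NF is conservative over higher-order arithmetic without choice. We also show that the Boolean prime ideal theorem, and with it a linear ordering of the universe, can be added to NF at no cost in consistency strength. The proofs rest on a new model of tangled type theory, built with finite supports and without choice, and they do not assume the consistency of NF.
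\end{abstract}

\tableofcontents

\newpage

\section{Introduction}

\subsection{Introductory note}

Quine introduced New Foundations (NF) in 1937 \cite{nf}. Specker showed that it refutes Choice and therefore proves Infinity \cite{notac}. Hence NF is at least as strong as TST + Inf, the simple theory of types with the axiom of infinity. Jensen proved the consistency of the variant with urelements \cite{nfu}, and Holmes reduced the consistency of NF itself to that of tangled type theory, TTT \cite{tangled}. Holmes and Wilshaw then constructed a model of TTT \cite{hw}.

Their construction needs a strong limit cardinal of uncountable cofinality, which is far beyond the reach of type theory. They conjecture that Specker's lower bound is the true strength of NF \cite[\S5.5]{hw}. They also leave open whether NF is consistent with a linear ordering of the universe, or with the Boolean prime ideal theorem (BPI); both fail in their models \cite[\S5.2]{hw}. We know of no later progress on these questions, and we settle all three.

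For a sentence $\phi$ of TST, let $\phi^X$ say that $\phi$ holds when the types are read as $X,\Pow(X),\Pow^2(X),\ldots$. Let PW say that the power set of a well-orderable set is well-orderable.

\begin{theorem}[main theorem]\label{thm:main}
The following hold for every sentence $\phi$ of TST, provably in primitive recursive arithmetic (PRA).
\begin{enumerate}
\item TST + Inf proves $\phi$ iff NF proves that $\phi^X$ holds for every infinite set $X$.
\item TST + Inf + BPI proves $\phi$ iff NF + BPI proves that $\phi^X$ holds for every infinite set $X$.
\item TST + Inf + AC proves $\phi$ iff NF + BPI + PW proves that $\phi^X$ holds for every infinite well-orderable set $X$.
\end{enumerate}
\end{theorem}

Taking $\phi$ to be a contradiction shows that NF is equiconsistent with TST + Inf. Section \ref{s:conclusions} draws this and other consequences, among them the consistency with ZF of a Specker tree of infinite rank, which is also asked about in \cite{hw}.

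\subsection{Debts to earlier work}

The plan of the model comes from \cite{hw}. We take from it the use of symmetry to keep the types small, the indexing of copies of lower types by descending sequences of levels, and the coding of an element by a support together with an invariant. We also take the device of making each lower type encode all the others and then obtaining extensionality by a Cantor--Schr\"oder--Bernstein argument. Our Proposition \ref{prop:descent} does the work of their result on unions of singletons.

What is new is the structure on the atoms. In place of litters and near-litters we use a random graph, presented in the manner of Rado \cite{rado}. In place of their $f$ maps we use generic surjections. Finite supports then suffice, and their Freedom of Action theorem is replaced by a one-point extension property. The types can be defined outright, with no recursion, and each costs one power set in the metatheory.

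The route from a Ramsey theorem to BPI is due to Halpern \cite{halpern} and, in general form, to Blass \cite{blass}. The Ramsey theorem we need is due to Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{ehn}. It is not used for part (1) of the main theorem.

\section{The relevant theories}

\subsection{TST, NF and natural models}\label{ss:theories}

TST has a type of variables for each natural number. The formula $x=y$ is well-formed when $x$ and $y$ have the same type, and $x\in y$ is well-formed when the type of $y$ is one more than that of $x$. The axioms are the universal closures of all well-formed instances of extensionality and comprehension. Write $\phi^*$ for the result of erasing the types in $\phi$, keeping distinct variables distinct. The axioms of NF are the sentences $\phi^*$ for $\phi$ an axiom of TST.

Inf says that type 0 is not finite. AC is the scheme saying that each type can be well-ordered. BPI is the scheme saying, for each type, that every nontrivial Boolean algebra with elements of that type has an ultrafilter. Relations are sets of Kuratowski pairs, and a Boolean algebra is given by its order relation. Over NF, the names BPI and PW refer to the untyped sentences.

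Let $X$ be a new variable of type 1. Formally, $\phi^X$ is obtained from $\phi$ by restricting each variable of type $i$ to $\Pow^i(X)$, where $\Pow^0(X)=X$. Here $x\in\Pow^{i+1}(X)$ abbreviates $(\forall y\in x: y\in\Pow^i(X))$, so $\phi^X$ is again a formula of TST. We call $(X,\Pow(X),\ldots)$ the {\em natural model\/} over $X$.

NF proves each axiom of TST + Inf for the natural model over an infinite $X$. BPI passes down to that model, and PW gives each instance of AC in it if $X$ is well-orderable. This proves the left-to-right implications of Theorem \ref{thm:main}. The rest of the paper concerns their converses.

\subsection{Tangled type theory}

The types of TTT are the positive integers or, more generally, the nonzero ordinals below some $\lambda$. There is a membership relation between any two types $\beta<\alpha$. If $\phi$ is a sentence of TST with types at most $k$, and $s$ is a sequence $s_0<\dots<s_k$ of types of TTT, then $\phi[s]$ is obtained by replacing type $i$ with type $s_i$. The axioms of TTT are all the $\phi[s]$ for $\phi$ an axiom of TST.

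The next lemma is the reduction of \cite{tangled}, which builds on \cite{nfu} and \cite{ambiguity}. We include a proof because we need it in a weak metatheory. A proof-theoretic treatment of ambiguity was given by Crabb\'e \cite{crabbe}.

\begin{lemma}[from TTT to NF]\label{lem:ttt}
Let $\Sigma$ be a primitive recursive set of sentences of TST. If TTT, with the positive integers as types, is consistent with the set of all $\phi[s]$ for $\phi\in\Sigma$, then NF is consistent with $\{\phi^*:\phi\in\Sigma\}$. This implication is provable in PRA.
\end{lemma}

\begin{proof}
The implication is $\Pi^0_2$, and WKL$_0$ is conservative over PRA for such sentences \cite[\S IX.3]{simpson}. So we argue in WKL$_0$, where the completeness theorem is available.

Add the axioms of TST to $\Sigma$ and put its members in prenex form. Take a countable model of all the $\phi[s]$, together with its satisfaction relation. Give each $\phi[s]$ Skolem functions by choosing least witnesses. Skolemize the sentences $\phi^*$, with separate function symbols for distinct $\phi$, and add a constant $c$. If these sentences are inconsistent, Herbrand's theorem gives a propositionally unsatisfiable finite set $H$ of closed instances of the Skolemized sentences and of the equality axioms.

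Let $s$ be a finite increasing sequence of types. For a closed term $t$ and a position $i$ far enough from both ends of $s$, we define a value $t(s,i)$ of type $s_i$. The value $c(s,i)$ is the least element of that type. Suppose $F$ is the Skolem symbol for a variable of type $d$ in $\phi$, its arguments correspond to variables of types $d_1,\dots,d_m$, and the highest type in $\phi$ is $k$. Then $F(t_1,\dots,t_m)(s,i)$ is obtained by applying the corresponding Skolem function of $\phi[s_{i-d},\dots,s_{i-d+k}]$ to the values $t_j(s,i-d+d_j)$. Say that $t=u$ holds at $(s,i)$ if $t(s,i)=u(s,i)$, and that $t\in u$ holds at $(s,i)$ if $t(s,i)$ is a member of $u(s,i+1)$.

There is a number $R$ such that the truth values at $(s,i)$ of the atomic sentences in $H$ depend only on $s_{i-R},\dots,s_{i+R}$. By the finite Ramsey theorem there are arbitrarily long $s$ for which these truth values are the same at all positions $i$ at distance at least $R$ from the ends. Take such an $s$, sufficiently long, and let $i$ be its middle position.

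The common truth assignment satisfies $H$. Given an instance of the Skolemized $\phi^*$, read each term that replaces a variable of type $d$ at position $i+d$. The result is an instance of the Skolemized $\phi[s_i,\dots,s_{i+k}]$, so it is true. Each equality axiom can likewise be read as a well-typed instance of the laws of equality. This contradicts the choice of $H$.
\end{proof}

\section{Description of the model}\label{s:model}

The theory in which we carry out the construction is called the {\em ground theory}. On a first reading it may be taken to be ZF. Section \ref{ss:formal} explains why TST + Inf suffices when the number of types is finite.

\subsection{Parameters}

We write $A^{<\omega}$ for the set of finite sequences from $A$, and $\cat$ for concatenation.

\begin{definition}[parameters]\label{def:params}
Fix an ordinal $\lambda$ and an increasing family of sets $\Theta_\alpha$ ($\alpha\leq\lambda$). For each $\alpha<\lambda$ we require $\omega\cup(\alpha+1)\subseteq\Theta_\alpha$, and we fix an injection
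$$j_\alpha:\Pow(\Theta_\alpha^{<\omega})\to\Theta_{\alpha+1}.$$
Put $\Theta=\Theta_\lambda$. A {\em level\/} is a nonzero ordinal below $\lambda$. The levels will index our types. A {\em path from $\alpha$ to $\beta$\/} is a strictly decreasing finite sequence of ordinals below $\lambda$ which begins with $\alpha$ and ends with $\beta$. A path may have length one, and it may end in 0.
\end{definition}

In ZF one can take $\Theta_\alpha=V_{\omega\cdot(\alpha+1)}$, with inclusions for the $j_\alpha$.

The construction has two versions. In the {\em ordered version\/} a linear ordering of $\Theta$ is a further parameter. In the {\em plain version}, every clause about orderings is to be ignored. Only Section \ref{ss:bpi} needs the ordered version.

\subsection{The atoms}

\begin{definition}[$\alpha$-structure]\label{def:structure}
Let $\alpha$ be a level. An {\em $\alpha$-structure\/} is a set of points with the following data.
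\begin{enumerate}
\item Each point has a {\em sort}, which is a path beginning with $\alpha$. Points of sort $(\alpha)$ are {\em top\/} points, and the others are {\em lower\/} points.
\item A lower point of sort $t\cat\gamma$, where $t$ ends in $\delta$, has a {\em colour\/} in $\Theta_\delta$. It also has a {\em list}, which is a finite sequence of points whose sorts properly extend $t$.
\item There is a symmetric {\em adjacency\/} relation. It can hold only between a point of some sort $t$ and a point of sort $t\cat 0$.
\item The points of each sort are linearly ordered. Points of different sorts are not compared.
\end{enumerate}
A set is {\em closed\/} if it contains the entries of the lists of its members, and $\cl(A)$ is the least closed set including $A$. We require that each point have finite closure, and that the relation ``is an entry of the list of'' have no cycles.

A {\em configuration\/} is a finite $\alpha$-structure. An {\em embedding\/} is an injection preserving sorts, colours, lists, adjacency, non-adjacency and order.
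\end{definition}

Entries of lists are always lower points. Also, for each sort there is exactly one sort whose points may be adjacent to its points: it is $t$ for the sort $t\cat0$, and it is $t\cat 0$ for a sort $t$ not ending in 0.

We now build a generic $\alpha$-structure for every $\alpha$, using the same supply of labels for all of them.

\begin{definition}[labels]
A {\em label\/} is a finite formal term $a=[c_a,f_a,n_a,r_a,m_a]$, generated inductively, where
\begin{itemize}
\item $c_a\in\Theta$ and $m_a\in\omega$;
\item $f_a$ is a finite sequence of pairs $(u,b)$, with $u$ a path and $b$ a label;
\item $n_a$ is a finite sequence of labels;
\item $r_a$ is a finite sequence of labels and integers.
\end{itemize}
Let $\Omega$ be the set of labels.
\end{definition}

A label is a finite string of elements of $\Theta$ and punctuation marks. In the ordered version, $\Omega$ therefore has a linear ordering. Extend it to the disjoint union of $\mathbb Z$ and $\Omega$ by putting $\mathbb Z$ first, in its usual order. Let $\pos(a)=r_a\cat a$. Define $a<b$ to mean that $\pos(a)$ precedes $\pos(b)$ lexicographically, with proper initial segments coming first. This is a linear ordering of $\Omega$, and it is the one we use from now on.

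\begin{lemma}\label{lem:cut}
Let $F_0,F_1$ be finite sets of labels with $F_0<F_1$. There is a sequence $r$ such that $F_0<a<F_1$ for every label $a$ with $r_a=r$.
\end{lemma}

\begin{proof}
Let $z$ be an integer below every entry of every $\pos(b)$ with $b\in F_0\cup F_1$. Take $r=(z)$ if $F_0$ is empty, and $r=\pos(\max F_0)\cat z$ otherwise.
\end{proof}

\begin{definition}[atoms]
The points of $M_\alpha$, called {\em atoms}, are the pairs $(t,a)$ with $t$ a path beginning with $\alpha$ and $a\in\Omega$. The sort of $(t,a)$ is $t$.

Consider a lower atom $(t\cat\gamma,a)$, where $t$ ends in $\delta$. Its colour is $c_a$ if $c_a\in\Theta_\delta$, and 0 otherwise. If $f_a=((u_i,b_i))_{i<k}$ and every $u_i$ begins below $\delta$, its list is $((t\cat u_i,b_i))_{i<k}$. Otherwise its list is empty.

The atoms $(t,a)$ and $(t\cat0,b)$ are adjacent iff $a$ is an entry of $n_b$ or $b$ is an entry of $n_a$. Atoms of the same sort are ordered by their labels.

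We write $D_\alpha$ for the set of lower atoms of $M_\alpha$.
\end{definition}

The labels in the list of an atom are proper subterms of its own label. Hence closures are finite and there are no cycles, so $M_\alpha$ is an $\alpha$-structure.

\begin{lemma}[extension property]\label{lem:extension}
If $A$ is a closed subset of a configuration $C$, then every embedding of $A$ into $M_\alpha$ extends to an embedding of $C$.
\end{lemma}

\begin{proof}
Since there are no cycles, we can pass from $A$ to $C$ by adding one point at a time, keeping the set closed. So assume that $A\subseteq M_\alpha$ and $C=A\cup\{x\}$. The list of $x$, if it has one, lies in $A$. Let $t$ be the sort of $x$. We choose a label $a$ as follows.

If $x$ is a lower point, write $t=t'\cat\gamma$. Let $c_a$ be the colour of $x$, and let $f_a$ be its list with $t'$ removed from the front of each sort. If $x$ is a top point, choose $c_a$ and $f_a$ arbitrarily. Let $n_a$ enumerate the labels of the neighbours of $x$. Use Lemma \ref{lem:cut} to choose $r_a$ so that $a$ falls in the required position among the labels of the points of $A$ of sort $t$. Finally, choose $m_a$ so that $a$ does not occur as a subterm, proper or not, of the label of any point of $A$.

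The atom $(t,a)$ is outside $A$ and has the required colour, list and position. Only one sort can contain its neighbours, and $a$ is not an entry of $n_b$ for any label $b$ of a point of $A$. So its neighbours in $A$ are exactly those of $x$.
\end{proof}

A {\em partial isomorphism\/} of $M_\alpha$ is an embedding of a finite closed subset of $M_\alpha$ into $M_\alpha$. Its inverse is again one. By Lemma \ref{lem:extension}, it can be extended so that its domain includes any given finite set. We use partial isomorphisms throughout in place of automorphisms, and this is how we avoid choice.

\begin{definition}[pattern]
Let $\bar a$ be a finite sequence of atoms of $M_\alpha$. Enumerate its closure without repetitions, taking first the entries of $\bar a$, and then the entries of the lists of the atoms already enumerated, in turn. This transfers the structure on the closure to an initial segment of $\omega$. Record that structure and the positions of the entries of $\bar a$. The record involves only natural numbers, ordinals $\leq\alpha$ and colours in $\Theta_\alpha$. By a fixed convention we write it as a sequence $\tp(\bar a)\in\Theta_\alpha^{<\omega}$, the {\em pattern\/} of $\bar a$.
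\end{definition}

Thus $\tp(\bar a)=\tp(\bar b)$ iff some partial isomorphism sends $\bar a$ to $\bar b$. Although the labels draw on all of $\Theta$, the patterns of $M_\alpha$ draw only on $\Theta_\alpha$.

\subsection{Invariance and supports}

A {\em code\/} at level $\alpha$ is a pair $w=(\theta,\bar a)\in\Theta\times M_\alpha^{<\omega}$. A partial isomorphism $p$ defined on the entries of $\bar a$ acts by $pw=(\theta,p\bar a)$.

\begin{definition}[$\alpha$-set]
An {\em $\alpha$-set\/} is a set $Y$ with a partial surjection $\nu$ from the codes onto $Y$, its {\em presentation}, which satisfies the following condition. If $\nu(v)$ and $\nu(w)$ are defined and equal, and the partial isomorphism $p$ is defined on $v$ and $w$, then $\nu(pv)$ and $\nu(pw)$ are defined and equal. The members of $\dom(\nu)$ are the {\em codes of $Y$}.
\end{definition}

Any set of codes preserved by partial isomorphisms is an $\alpha$-set, presented by the identity. The atoms of a given sort form an $\alpha$-set, presented by $(0,(x))\mapsto x$.

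\begin{definition}[invariance]
Let $S\subseteq M_\alpha$ be finite, and let $R$ be a relation between $\alpha$-sets $Y_1,\dots,Y_k$ with presentations $\nu_1,\dots,\nu_k$. We say that $R$ is {\em $S$-invariant\/} if
$$R(\nu_1(w_1),\dots,\nu_k(w_k))\ \text{ implies }\ R(\nu_1(pw_1),\dots,\nu_k(pw_k))$$
whenever $p$ is a partial isomorphism which fixes $S$ pointwise and is defined on all the $w_i$. It is {\em invariant\/} if it is $\emptyset$-invariant, and {\em supported\/} if it is $S$-invariant for some finite $S$. These terms apply to a function through its graph. An element $y$ is {\em $S$-fixed\/} if $\{y\}$ is $S$-invariant.
\end{definition}

Enlarging $S$ preserves $S$-invariance, so supports may be taken closed. The definition of an $\alpha$-set says that equality is invariant. It also shows that $\nu$ is an invariant map from $\dom(\nu)$ to $Y$, and that $\nu(w)$ is $S$-fixed when $S$ contains the atoms of $w$.

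\begin{lemma}[definability]\label{lem:definability}
\leavevmode
\begin{enumerate}
\item A union of $S$-invariant relations is $S$-invariant.
\item A relation is $S$-invariant if it is first-order definable from $S$-invariant relations, with quantifiers over $\alpha$-sets and with $S$-fixed parameters.
\item If two $\alpha$-sets have invariant injections into each other, then these determine an invariant bijection between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), conjunction and rearrangement of variables are clear, and negation follows by using $p^{-1}$. For an existential quantifier, extend $p$ so that it is defined on a code of a witness. A parameter $y$ is eliminated by quantifying over the $S$-invariant set $\{y\}$.

For (3), let $F:Y\to Z$ and $G:Z\to Y$ be the injections. Put $C_0=Y\setminus G[Z]$, $C_{n+1}=G[F[C_n]]$ and $C=\bigcup_nC_n$. These sets are invariant by (1) and (2). Hence so is the usual bijection, which is $F$ on $C$ and $G^{-1}$ elsewhere.
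\end{proof}

\begin{lemma}[supported power sets]\label{lem:power}
Let $Y$ be an $\alpha$-set whose codes lie in $\Theta_\alpha\times M_\alpha^{<\omega}$. The set $\Pow_\alpha(Y)$ of supported subsets of $Y$ has a canonical presentation, with codes in $\Theta_{\alpha+1}\times M_\alpha^{<\omega}$, for which membership between $Y$ and $\Pow_\alpha(Y)$ is invariant.
\end{lemma}

\begin{proof}
Let $\nu$ present $Y$. For $Q\subseteq\Theta_\alpha^{<\omega}$ and $\bar s\in M_\alpha^{<\omega}$, put
$$\nu'(j_\alpha(Q),\bar s)=\{\nu(\theta,\bar a):(\theta,\bar a)\in\dom(\nu)\ \wedge\ \theta\cat\tp(\bar s\cat\bar a)\in Q\}.$$
Regard $\dom(\nu)$ and $\dom(\nu')$ as $\alpha$-sets. The condition $\theta\cat\tp(\bar s\cat\bar a)\in Q$ is an invariant relation between them, because partial isomorphisms preserve patterns. By Lemma \ref{lem:definability}, the relation $y\in\nu'(w)$ between $Y$ and $\dom(\nu')$ is invariant. Therefore each $\nu'(w)$ is supported. The relation $\nu'(v)=\nu'(w)$ is also invariant, since it says that $(\forall y\in Y:y\in\nu'(v)\leftrightarrow y\in\nu'(w))$.

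It remains to see that $\nu'$ is onto. Let $Z\subseteq Y$ be $S$-invariant, let $\bar s$ enumerate $S$, and let
$$Q=\{\theta\cat\tp(\bar s\cat\bar a):\nu(\theta,\bar a)\in Z\}.$$
If $\tp(\bar s\cat\bar a)=\tp(\bar s\cat\bar b)$, then a partial isomorphism fixing $S$ sends $\bar a$ to $\bar b$. It follows that $\nu'(j_\alpha(Q),\bar s)=Z$.
\end{proof}

\subsection{Copies of lower levels}

Let $\sigma=\sigma'\cat\beta$ be a path from a level $\alpha$ to a level $\beta$. Define
$$i_\sigma:M_\beta\to M_\alpha,\qquad i_\sigma(t,a)=(\sigma'\cat t,a).$$
This is a bijection onto the atoms whose sorts begin with $\sigma$. By the definition of the atoms, it preserves adjacency, non-adjacency and order, and it preserves the colours and lists of lower atoms. When $\beta<\alpha$, the top atoms of $M_\beta$ acquire colours and lists in $M_\alpha$. Since $\beta\neq0$, we also have:
\begin{equation}\label{eq:separate}
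\begin{gathered}
\text{no atom of $i_\sigma[M_\beta]$ is adjacent to, or comparable with,}\\
\text{an atom outside $i_\sigma[M_\beta]$.}
\end{gathered}
\end{equation}

\begin{lemma}[transport]\label{lem:transport}
If $Y$ is a $\beta$-set with presentation $\nu$, then $\nu\circ i_\sigma^{-1}$ presents the same set as an $\alpha$-set, which we call $Y^\sigma$. An $S$-invariant relation between $\beta$-sets is $i_\sigma[S]$-invariant as a relation between the corresponding $\alpha$-sets.
\end{lemma}

\begin{proof}
A partial isomorphism $p$ of $M_\alpha$ preserves sorts. So $i_\sigma^{-1}\circ p\circ i_\sigma$ is a partial isomorphism of $M_\beta$, and it fixes $S$ if $p$ fixes $i_\sigma[S]$. Apply the definitions to this map.
\end{proof}

If $\rho$ is a path from $\beta$ to a level $\gamma$ and $Y$ is a $\gamma$-set, then $(Y^\rho)^\sigma=Y^{\sigma'\cat\rho}$.

\subsection{Types and membership defined}

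\begin{definition}[types]
For each level $\alpha$, let $B_\alpha=\Theta_\alpha\times D_\alpha^{<\omega}$, presented by the identity, and let
$$\tau_\alpha=\Pow_\alpha(B_\alpha).$$
For levels $\beta<\alpha$, write $\tau_\beta^\alpha$ for the $\alpha$-set $\tau_\beta^{(\alpha,\beta)}$.
\end{definition}

We have $\Theta_{\beta+1}\subseteq\Theta_\alpha$ and $i_{(\alpha,\beta)}[M_\beta]\subseteq D_\alpha$. By Lemma \ref{lem:power}, therefore,
\begin{equation}\label{eq:codes}
\text{every code of $\tau_\beta^\alpha$ belongs to $B_\alpha$.}
\end{equation}

\begin{lemma}[two surjections]\label{lem:surjections}
For levels $\beta<\alpha$ there are canonical invariant partial surjections from $B_\alpha$ onto $\tau_\beta^\alpha$, and from $\tau_\beta^\alpha$ onto $B_\alpha$.
\end{lemma}

\begin{proof}
By (\ref{eq:codes}), the presentation of $\tau_\beta^\alpha$ is the first of these.

For the second, let $N$ be the $\beta$-set of top atoms of $M_\beta$. For $x\in N$ put
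$$\eta(x)=\{(0,(y)):y\text{ is adjacent to }x\}\subseteq B_\beta.$$
This set is $\{x\}$-invariant, so it belongs to $\tau_\beta$. The map $\eta:N\to\tau_\beta$ is invariant, since it is definable from adjacency and membership. It is injective, since by Lemma \ref{lem:extension} any two distinct top atoms are distinguished by some neighbour. By Lemma \ref{lem:transport}, $\eta$ is also an invariant injection of $N^{(\alpha,\beta)}$ into $\tau_\beta^\alpha$.

Now send $x\in N$ to the pair consisting of the colour and the list of $i_{(\alpha,\beta)}(x)$ in $M_\alpha$. This is an invariant map from $N^{(\alpha,\beta)}$ to $B_\alpha$. It is onto, since by Lemma \ref{lem:extension} an atom of sort $(\alpha,\beta)$ can have any colour in $\Theta_\alpha$ together with any list from $D_\alpha$. Compose this map with $\eta^{-1}$.
\end{proof}

\begin{proposition}[extensions]\label{prop:ext}
For levels $\beta<\alpha$ there is a canonical invariant bijection
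$$\ext_{\beta,\alpha}:\tau_\alpha\to\Pow_\alpha(\tau_\beta^\alpha).$$
\end{proposition}

\begin{proof}
By (\ref{eq:codes}), Lemma \ref{lem:power} applies to $\tau_\beta^\alpha$. Taking preimages under an invariant partial surjection sends supported sets to supported sets. This operation is injective, and it is invariant because it is definable from the surjection and membership. So Lemma \ref{lem:surjections} gives invariant injections in both directions between $\Pow_\alpha(B_\alpha)$ and $\Pow_\alpha(\tau_\beta^\alpha)$. Apply Lemma \ref{lem:definability}(3).
\end{proof}

\begin{definition}[membership]
For $x\in\tau_\beta$ and $y\in\tau_\alpha$ with $\beta<\alpha$, we declare $x$ to be a member of $y$ iff $x\in\ext_{\beta,\alpha}(y)$.
\end{definition}

The structure is now defined. Its membership relation between $\tau_\beta^\alpha$ and $\tau_\alpha$ is invariant.

\section{Verification of the model}\label{s:verification}

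\subsection{Descent of supports}

Passing from $M_\beta$ to $M_\alpha$ gives new structure to the top atoms of $M_\beta$, and so creates new supported subsets of $\tau_\beta$. The essential point is that it creates no new supported subsets of any set coded by lower atoms of $M_\beta$.

\begin{lemma}[locality]\label{lem:locality}
Let $\sigma$ be a path from a level $\alpha$ to a level $\beta$, and write $i=i_\sigma$. Let $S\subseteq M_\alpha$ be finite and closed, and let $S'=i^{-1}[S]$. Suppose that $p$ is a partial isomorphism of $M_\beta$ which fixes $S'$ pointwise, and that $\dom(p)\subseteq S'\cup D_\beta$. Then
$$q={\tt id}_S\cup(i\circ p\circ i^{-1})$$
is a partial isomorphism of $M_\alpha$.
\end{lemma}

\begin{proof}
The two maps agree on the overlap $i[S']$ of their domains. Since $p$ is injective and fixes $S'$, it sends atoms outside $S'$ to atoms outside $S'$. So $q$ is an injective function, and it preserves sorts.

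An atom of $S$ is fixed, and so are the entries of its list, because $S$ is closed. Any other atom of $\dom(q)$ is $i(x)$ for a lower atom $x\in\dom(p)$. Its colour and list are then those of $x$, transported by $i$, and the same holds for $i(p(x))$ and $p(x)$. Hence $\dom(q)$ is closed, and $q$ preserves colours and lists.

Finally, consider adjacency and order between two atoms of $\dom(q)$. If both lie outside $i[M_\beta]$, they are in $S$ and are fixed. If both lie inside, they are in $i[\dom(p)]$, and we use the fact that $p$ is an embedding. If exactly one lies inside, then by (\ref{eq:separate}) the two are unrelated, and so are their images.
\end{proof}

\begin{proposition}[descent]\label{prop:descent}
Let $\sigma$ be a path from a level $\alpha$ to a level $\beta$, and let $Y$ be a $\beta$-set whose codes contain only lower atoms. A subset of $Y$ is supported in $Y^\sigma$ iff it is supported in $Y$.
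\end{proposition}

\begin{proof}
One direction is Lemma \ref{lem:transport}. For the other, let $Z\subseteq Y^\sigma$ be $S$-invariant, with $S$ closed, and put $S'=i_\sigma^{-1}[S]$. This is a closed subset of $M_\beta$. We show that $Z$ is $S'$-invariant in $Y$.

Let $\nu$ present $Y$, let $\nu(w)\in Z$, and let $p$ be a partial isomorphism of $M_\beta$ which fixes $S'$ and is defined on $w$. Restrict $p$ to the union of $S'$ and the closure of the atoms of $w$. That closure consists of lower atoms, so Lemma \ref{lem:locality} applies. It gives a partial isomorphism of $M_\alpha$ which fixes $S$ and sends $i_\sigma(w)$ to $i_\sigma(pw)$. Hence $\nu(pw)\in Z$.
\end{proof}

\subsection{The structure is a model of TTT}

Fix levels $s_0<\dots<s_k$, and put $\alpha=s_k$. We regard all the types in this sequence as $\alpha$-sets, by setting
$$Y_i=\tau_{s_i}^{(s_k,s_{k-1},\dots,s_i)}.$$
The underlying set of $Y_i$ is still $\tau_{s_i}$.

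\begin{proposition}\label{prop:along}
For $i<k$, membership between $Y_i$ and $Y_{i+1}$ is invariant. A subset of $Y_i$ is the extension of an element of $Y_{i+1}$ iff it is supported, and the element is then unique.
\end{proposition}

\begin{proof}
Let $\gamma=s_i$, $\beta=s_{i+1}$ and $\sigma=(s_k,\dots,s_{i+1})$. Then $Y_i=(\tau_\gamma^\beta)^\sigma$ and $Y_{i+1}=\tau_\beta^\sigma$. Membership between $\tau_\gamma^\beta$ and $\tau_\beta$ is invariant, so the first claim follows from Lemma \ref{lem:transport}.

By Proposition \ref{prop:ext}, the extensions of elements of $\tau_\beta$ are exactly the supported subsets of $\tau_\gamma^\beta$, each occurring once. By (\ref{eq:codes}), the codes of $\tau_\gamma^\beta$ contain only lower atoms of $M_\beta$. So by Proposition \ref{prop:descent} these are exactly the supported subsets of $Y_i$.
\end{proof}

\begin{theorem}\label{thm:model}
The types $\tau_\alpha$, with the membership relations above, satisfy every axiom of TTT.
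\end{theorem}

\begin{proof}
An axiom refers to the types along one sequence $s_0<\dots<s_k$. Extensionality is the uniqueness in Proposition \ref{prop:along}. An instance of comprehension defines a subset of some $Y_i$, with $i<k$, using equality, membership, quantifiers over the $Y_j$ and finitely many parameters. Choose codes for the parameters and let $S$ be the set of their atoms. By Lemma \ref{lem:definability} the subset is $S$-invariant, so it is the extension of an element of $Y_{i+1}$.
\end{proof}

\subsection{The ground reappears as a natural model}

We keep the sequence $s$ and the notation $Y_i$, taking $k$ as large as the sentence under discussion requires.

\begin{lemma}\label{lem:fixed}
If $i<k$ and $A\subseteq Y_i$ consists of $S$-fixed elements, then every subset of $A$ is the extension of an $S$-fixed element of $Y_{i+1}$.
\end{lemma}

\begin{proof}
A subset of $A$ is a union of $S$-invariant singletons, so it is $S$-invariant. By Proposition \ref{prop:along} it is the extension of a unique element. That element is definable from the subset and membership, so it is $S$-fixed.
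\end{proof}

\begin{proposition}\label{prop:ground}
Let $U\subseteq\Theta_0$, and let $\psi$ be a sentence of TST true in the natural model over $U$ in the ground. Then the structure satisfies $(\exists X:\psi^X)[s]$.
\end{proposition}

\begin{proof}
For $u\in U$, the code $(u,())$ contains no atoms, so it is an $\emptyset$-fixed element of $B_{s_0}$. Its singleton is thus an $\emptyset$-fixed element of $\tau_{s_0}$, and hence of $Y_0$. Let $A_0$ be the set of these singletons. Let $A_{i+1}$ be the set of elements of $Y_{i+1}$ whose extensions are included in $A_i$.

By Lemma \ref{lem:fixed} and induction, $A_{i+1}$ consists of $\emptyset$-fixed elements, and every subset of $A_i$ is the extension of exactly one of them. So $(A_0,A_1,\ldots)$ is isomorphic to $(U,\Pow(U),\ldots)$. It is also the natural model, in the sense of the structure, over the element $X\in Y_1$ with extension $A_0$.
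\end{proof}

The next result is the counterpart of a theorem in \cite[\S5.2]{hw}.

\begin{proposition}\label{prop:pw}
If the ground satisfies AC, then the structure satisfies ${\rm PW}[s]$.
\end{proposition}

\begin{proof}
Suppose that the structure regards some relation as a well-ordering of a set with extension $A\subseteq Y_0$. Choose $S$ so that $A$ and the induced relation on $A$ are $S$-invariant. The $S$-fixed elements of $Y_0$ form an $S$-invariant set, by Lemma \ref{lem:definability}(1). So the elements of $A$ which are not $S$-fixed form an $S$-invariant set, and this is a set of the structure. If it were nonempty, it would have a least element, which would be $S$-fixed by Lemma \ref{lem:definability}(2). Thus every element of $A$ is $S$-fixed.

By Lemma \ref{lem:fixed}, the elements of $Y_1$ with extensions included in $A$ are $S$-fixed too. Well-order them in the ground. This ordering is $S$-invariant, since every relation on $S$-fixed elements is. The corresponding set of Kuratowski pairs in $Y_3$ is definable from it, so it is a set of the structure. It is the required well-ordering.
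\end{proof}

\subsection{The prime ideal theorem}\label{ss:bpi}

In this subsection the ground satisfies BPI. We use its standard consequences that propositional logic is compact and that every set can be linearly ordered \cite[Chapter 2]{jech}. In particular we can, and do, use the ordered version of the construction.

We quote one result from finite combinatorics. Consider finite structures with relations and set-valued functions, where substructures must be closed under the functions. A {\em free amalgamation class\/} is a class of such structures which is closed under isomorphism, under substructures, under disjoint unions, and under taking the union of two structures over a common substructure with no added relations or function values.

\begin{theorem}[{\cite[Theorem 1.3]{ehn}}]\label{thm:ehn}
Let $\mathcal K$ be a free amalgamation class, and let $\vec{\mathcal K}$ consist of its members equipped with arbitrary linear orderings. For all $A,C\in\vec{\mathcal K}$ there is $C'\in\vec{\mathcal K}$ such that, for every 2-colouring of the embeddings $A\to C'$, there is an embedding $d:C\to C'$ for which all the maps $d\circ e$, with $e:A\to C$ an embedding, have the same colour.
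\end{theorem}

The proof uses the Hales--Jewett theorem and explicit constructions on finite structures, so it is available in TST + Inf.

\begin{lemma}\label{lem:ramsey}
Let $S$, $A_1,\dots,A_m$ and $C$ be finite closed subsets of $M_\alpha$, with $S\subseteq A_j\subseteq C$. For each $j$, let $\chi_j$ be a 2-colouring of the embeddings $A_j\to M_\alpha$ which fix $S$ pointwise. There is an embedding $g:C\to M_\alpha$, fixing $S$ pointwise, such that for each $j$ the value $\chi_j(g\circ e)$ is the same for all embeddings $e:A_j\to C$ which fix $S$ pointwise.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the class of unordered configurations which use only the sorts, colours and list lengths occurring in $C$. Treat sorts and colours as unary predicates. Treat the $l$th entry of a list as a unary function whose value is a singleton or is empty. Then $\mathcal K$ is a free amalgamation class. Indeed, each of the two pieces of a free amalgam is closed in it, so no cycle is created.

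Fix an ordering of the finitely many sorts. This turns the orderings of the separate sorts into linear orderings of $C$ and of the $A_j$, without changing the embeddings $A_j\to C$. Apply Theorem \ref{thm:ehn} $m$ times in succession, and then forget the comparisons between different sorts. We obtain a configuration $C'$ such that, given 2-colourings of the embeddings $A_j\to C'$ for all $j$, some embedding $d:C\to C'$ is homogeneous for all of them.

There are finitely many embeddings $h:S\to C'$. For each, use Lemma \ref{lem:extension} to choose an embedding $g_h:C'\to M_\alpha$ with $g_h\circ h={\tt id}_S$. Colour an embedding $e:A_j\to C'$ by $\chi_j(g_{e\restriction S}\circ e)$. Take $d$ homogeneous for these colourings, and put $g=g_{d\restriction S}\circ d$. Then $g$ fixes $S$. If $e:A_j\to C$ fixes $S$, then $(d\circ e)\restriction S=d\restriction S$, so the colour of $d\circ e$ is $\chi_j(g\circ e)$.
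\end{proof}

\begin{proposition}\label{prop:ultrafilter}
Let $\mathbb B$ be a nontrivial Boolean algebra whose domain is a subset of an $\alpha$-set. If its order relation is $S$-invariant, then it has an $S$-invariant ultrafilter.
\end{proposition}

\begin{proof}
We may replace $S$ by its closure, since a partial isomorphism which fixes $S$ fixes $\cl(S)$. By Lemma \ref{lem:definability}, the domain, meet and complement of $\mathbb B$ are $S$-invariant.

Let $\nu$ be the presentation. Call two codes of elements of $\mathbb B$ equivalent if a partial isomorphism fixing $S$ sends one to the other. Use the equivalence classes $[w]$ as propositional variables. Let $\Gamma$ consist of the formulas
\begin{align*}
[w]&\leftrightarrow([u]\wedge[v])&&\text{whenever }\nu(w)=\nu(u)\wedge\nu(v),\\
[v]&\leftrightarrow\neg[u]&&\text{whenever }\nu(v)=\neg\nu(u).
\end{align*}
An assignment satisfying $\Gamma$ gives the same value to codes of the same element, by the first scheme with $u=v$. It therefore defines a homomorphism $\mathbb B\to\{0,1\}$, and the preimage of 1 is an $S$-invariant ultrafilter. By compactness it suffices to satisfy each finite part of $\Gamma$.

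Fix any ultrafilter $\mathcal U$ on $\mathbb B$ in the ground. Given finitely many formulas of $\Gamma$, let $W$ be a finite set of codes which give rise to them. Let $C$ be the closure of $S$ and the atoms of the codes in $W$. Choose representatives $w_1,\dots,w_m\in W$ for the classes meeting $W$, and let $A_j$ be the closure of $S$ and the atoms of $w_j$. Colour an embedding $e:A_j\to M_\alpha$ fixing $S$ according to whether $\nu(ew_j)\in\mathcal U$. Take $g$ from Lemma \ref{lem:ramsey}.

Every $w\in W\cap[w_j]$ is $ew_j$ for some embedding $e:A_j\to C$ fixing $S$. So for $w\in W$, the truth value of $\nu(gw)\in\mathcal U$ depends only on $[w]$. Assign this value to $[w]$. As $g$ is a partial isomorphism fixing $S$, it preserves the meet and complement relations among the elements coded in $W$. As $\mathcal U$ is an ultrafilter, the given formulas are satisfied.
\end{proof}

\begin{corollary}\label{cor:bpi}
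The ordered version of the structure satisfies $\phi[s]$ for every instance $\phi$ of BPI.
\end{corollary}

\begin{proof}
Consider a nontrivial Boolean algebra of the structure with elements in $Y_i$. Its order relation is definable from a parameter, so it is supported. Being a Boolean algebra is a first-order property of this relation, so it is a Boolean algebra in the ground. Proposition \ref{prop:ultrafilter} gives a supported ultrafilter, which is a set of the structure by Proposition \ref{prop:along}.
\end{proof}

\subsection{Carrying out the construction in type theory}\label{ss:formal}

We now take TST + Inf as the ground theory. As usual, an object is identified with its iterated singletons when types need to be matched. Write $U_k$ for the set of all objects of type $k$.

\begin{lemma}\label{lem:params}
For each numeral $n$, TST + Inf proves that there are parameters with $\lambda=n$ such that $\Theta_0$ includes a copy of $U_0$.
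\end{lemma}

\begin{proof}
The Frege natural numbers appear in type 2. Quine's pair \cite{quinepair}, which has the same type as its projections, is then available from type 4 on. For $k\geq5$, a sequence $(x_l)_{l<m}$ of objects of type $k$ is coded by the object
$$\{\langle0,m\rangle\}\cup\{\langle l+1,z\rangle:l<m\wedge z\in x_l\}$$
of type $k$. So $U_k^{<\omega}$ injects definably into $U_k$, and $\Pow(U_k^{<\omega})$ injects definably into $U_{k+1}$.

For $\alpha\leq n$, let $\Theta_\alpha$ be the image of $U_{5+\alpha}$ in $U_{5+n}$ under the $(n-\alpha)$-fold singleton map. These sets increase with $\alpha$, and the injections just described give the $j_\alpha$. The set $\Theta_0$ includes copies of $U_0$ and of the natural numbers.
\end{proof}

Given these parameters, all the later objects lie within a fixed number of types above $\Theta$. Labels, atoms, patterns and codes are finite strings over $\Theta$, so they can be given the type of the elements of $\Theta$. Elements of $\tau_\alpha$ are sets of codes. Elements of $\Pow_\alpha(\tau_\beta^\alpha)$ are sets of sets of codes. The only recursions are on finite strings and on $\omega$, in each case with values in a set already given. Apart from the stated uses of BPI and AC, only finitely many choices are made at a time.

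Consequently, the arguments of Sections \ref{s:model} and \ref{s:verification} are proofs in the ground theory, as long as the statements that concern an arbitrary formula are read as schemes. These statements are Lemma \ref{lem:definability}(2), Theorem \ref{thm:model}, Proposition \ref{prop:ground} and Corollary \ref{cor:bpi}. The proof of each instance is generated by recursion on the formula, and it is moved to the type required by $n$ by raising all types uniformly. These proofs are obtained primitive recursively from $n$ and the formula.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The left-to-right implications were proved in Section \ref{ss:theories}. For the converses, let $T$ be the type theory in the part being proved, and suppose that $T+\neg\phi$ is consistent. Let $\psi$ be ${\rm Inf}\wedge\neg\phi$; in part (3), add the conjunct that type 0 is well-orderable. Let $\Sigma$ consist of $(\exists X:\psi^X)$, together with BPI in parts (2) and (3), and with PW in part (3).

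Any finite set of axioms of TTT and sentences $\chi[s]$ with $\chi\in\Sigma$ mentions only types below some $n$. Work in $T+\neg\phi$ with the parameters of Lemma \ref{lem:params}. Use the plain version in part (1), and the ordered version in parts (2) and (3). The sentence $\psi$ holds in the natural model over the copy of $U_0$. By Theorem \ref{thm:model}, Propositions \ref{prop:ground} and \ref{prop:pw}, and Corollary \ref{cor:bpi}, the theory $T+\neg\phi$ proves that the structure satisfies the given finite set of sentences. So a contradiction derived from that set translates primitive recursively into a contradiction in $T+\neg\phi$.

The hypothesis of Lemma \ref{lem:ttt} therefore holds. The relevant extension of NF is thus consistent with the existence of an infinite set $X$, well-orderable in part (3), for which $\phi^X$ fails.
\end{proof}

\section{Conclusions, further results, and questions}\label{s:conclusions}

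\subsection{The consistency strength of NF}

\begin{corollary}\label{cor:strength}
PRA proves that NF is equiconsistent with TST + Inf, and that NF + BPI + PW is equiconsistent with TST + Inf + AC.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to a contradiction. NF proves that $\mathbb N$ is an infinite well-orderable set, by Specker's theorem that NF proves Infinity \cite{notac}.
\end{proof}

TST + Inf is equiconsistent with Mac Lane set theory, which includes Choice \cite{mathias}, and hence with TST + Inf + AC. So all the theories in Corollary \ref{cor:strength} have the same strength.

There are two natural strengthenings of Theorem \ref{thm:main}(1), and both are false.

First, the conservation does not extend to statements that {\em some\/} set $X$ satisfies $\phi^X$. NF proves that some set cannot be well-ordered, and TST + Inf does not prove this at any type.

Second, NF is not interpretable in TST + Inf. NF is finitely axiomatizable \cite{hailperin}, so it would be interpretable in a finite subtheory, whose consistency TST + Inf proves. By Corollary \ref{cor:strength}, TST + Inf would then prove its own consistency.

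\subsection{What NF proves about ordinary mathematics}

Higher-order arithmetic $Z_\omega$ is TST with a zero and a successor function on type 0, Peano's axioms, and comprehension for the enlarged language. It has no choice axiom. Its sentences are read in NF as statements about the natural model over $\mathbb N$.

\begin{corollary}\label{cor:arithmetic}
A sentence of higher-order arithmetic is provable in NF iff it is provable in $Z_\omega$.
\end{corollary}

\begin{proof}
NF proves the axioms of $Z_\omega$. Conversely, suppose that $Z_\omega$ does not prove $\phi$. Let $\phi'$ be the sentence of TST saying that $\phi$ holds for every zero and successor function on type 0 which satisfy Peano's axioms. A model of $Z_\omega+\neg\phi$ shows that TST + Inf does not prove $\phi'$.

By Theorem \ref{thm:main}, it is consistent with NF that some set $X$ carries a Peano structure for which $\phi$ fails. Dedekind's categoricity argument is stratified, so it gives an isomorphism of this structure with $\mathbb N$. The isomorphism lifts to each iterated power set, so $\phi$ fails over $\mathbb N$.
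\end{proof}

Thus every consistency result for ZF that can be stated in higher-order arithmetic carries over to NF. For example, NF is consistent with the reals being a countable union of countable sets, by the Feferman--L\'evy model \cite[Chapter 10]{jech}. So NF does not prove countable choice for sets of reals. Likewise, NF is consistent with the determinacy of all games on the natural numbers, if ZF is.

\subsection{Global choice principles}

\begin{corollary}
If TST + Inf is consistent, then so is NF + BPI + PW + ``the universe is linearly ordered''.
\end{corollary}

\begin{proof}
It suffices to check that the usual derivation of a linear ordering from BPI is stratified. Let $I$ be the set of linear orderings of finite sets. The sets $\{r\in I:x\text{ is in the field of }r\}$ generate a proper filter on $I$. Applying BPI to the quotient algebra extends this filter to an ultrafilter $\mathcal U$. Put $x\leq y$ iff $\{r\in I:(x,y)\in r\}\in\mathcal U$. This formula is stratified, with $x$ and $y$ of the same type, and it defines a linear ordering of the universe.
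\end{proof}

The construction works for every ordinal $\lambda$, and this gives more.

\begin{corollary}[ZFC]
NF + BPI + PW has an $\omega$-model. In particular, it is consistent with Rosser's Axiom of Counting.
\end{corollary}

\begin{proof}
We use the case $\alpha=\omega$ of the theorem on $\alpha$-models in \cite[\S2.3.1]{hw}, which adapts an argument of Jensen. It concerns a model of TTT whose types are indexed by a strong limit cardinal of cofinality greater than $2^{\aleph_0}$, and which has, along every increasing sequence of types, an ordinal whose members have true order type $\omega$. It yields an $\omega$-model of NF satisfying every sentence that holds along all such sequences.

Take the ordered version of our structure, with such a cardinal as $\lambda$. The proof of Proposition \ref{prop:ground}, with $U=\omega$, supplies the required ordinal. BPI and PW hold along all sequences, by Corollary \ref{cor:bpi} and Proposition \ref{prop:pw}. Counting holds in every $\omega$-model, since it holds for each numeral.
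\end{proof}

\subsection{Specker trees in ZF}

The Specker tree of a cardinal has that cardinal at its root, and the children of a node $\mathfrak m$ are the cardinals $\mathfrak n$ with $2^{\mathfrak n}=\mathfrak m$. It is always well-founded. Holmes and Wilshaw obtain a tree of infinite rank in set theory with atoms, and ask whether one can exist in ZF \cite[\S5.4]{hw}.

\begin{theorem}
If ZF is consistent, it is consistent with the existence of a cardinal whose Specker tree has infinite rank.
\end{theorem}

\begin{proof}
Work in ZFC with the plain version and $\lambda=\omega+1$. We first replace $M_\omega$ by a structure with enough automorphisms. Regard $M_\omega$ as a first-order structure, with predicates for the sorts, colours and list lengths, and with relations for adjacency and for list entries. For each enumerated configuration, a single formula says that a tuple is a closed copy of it. By Lemma \ref{lem:extension} and a back-and-forth argument, that formula isolates a complete first-order type.

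Take a strongly $\omega$-homogeneous elementary extension, and let $M$ be the union of the closed copies of configurations in it. Then $M$ is an $\omega$-structure which is preserved by the automorphisms of the extension. It has the extension property, since each instance of that property is first-order. By homogeneity, every partial isomorphism of $M$ extends to an automorphism of $M$.

Form the permutation model with $M$ as its set of atoms, with group ${\tt Aut}(M)$ and with finite supports. Let $t$ be a path from $\omega$ to a level $\beta$. The points whose sorts begin with $t$ form a $\beta$-structure $M_t$, once the colours and lists of the points of sort $t$ are forgotten. Let $D_t$ be its set of lower points. Let $B_t=\Theta_\beta\times D_t^{<\omega}$, and let $X_t$ be the power set of $B_t$ in the permutation model.

The proof of Lemma \ref{lem:locality} uses only Definition \ref{def:structure}, so it applies to $M_t\subseteq M$. As in Proposition \ref{prop:descent} and Lemma \ref{lem:power}, the members of $X_t$ are therefore exactly the sets
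$$\{(\theta,\bar a)\in B_t:\theta\cat\tp(\bar s\cat\bar a)\in Q\},\qquad Q\subseteq\Theta_\beta^{<\omega},\quad\bar s\in M_t^{<\omega},$$
with patterns computed in $M_t$. For $0<\gamma<\beta$, the two maps of Lemma \ref{lem:surjections} now give partial surjections in both directions between $B_t$ and $X_{t\cat\gamma}$. They commute with automorphisms, so they belong to the permutation model. In that model, therefore,
$$2^{|X_{t\cat\gamma}|}=2^{|B_t|}=|X_t|.$$
The paths $(\omega,n,n-1,\dots,1)$ give arbitrarily long finite branches in the Specker tree of $|X_{(\omega)}|$.

Put $X=X_{(\omega)}$. The existence of these branches says that for every $n$ there are subsets $Z_0,\dots,Z_n$ of $X$, with $Z_n=X$, such that each $\Pow(Z_l)$ with $l<n$ is equinumerous with $Z_{l+1}$. This statement involves only a bounded number of power sets above $X$. The Jech--Sochor embedding theorem \cite[Theorem 6.1]{jech} reproduces any prescribed initial segment of a permutation model in a model of ZF, so the statement transfers.
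\end{proof}

\subsection{A remaining question}

Finite supports produce infinite Dedekind-finite sets, so countable choice fails in our models. The models of \cite{hw} can satisfy dependent choice, but they have no linear ordering of the universe. We do not know whether NF is consistent with dependent choice together with BPI, or even with countable choice together with a linear ordering of the universe.

\end{document}
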